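\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\textup{i}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\iv}[1]{\langle #1\rangle}

\begin{document}

\title[Local connectivity of quadratic Siegel Julia sets]{Local connectivity of Julia sets of quadratic polynomials with Jordan Siegel disks}
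\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By extending the weak expansion property near Siegel disk boundaries beyond bounded type, we prove that a quadratic polynomial with a cycle of Siegel disks has a locally connected Julia set if and only if these disks are Jordan domains and the critical point lies on the boundary of one of them. No arithmetic condition is assumed. This answers a question of Dezotti and Roesch. In particular, if $\theta$ is of sufficiently high type, then the Julia set of $e^{2\pi\ii\theta}z+z^2$ is locally connected exactly when $\theta$ is a Herman number.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

Let $P$ be a quadratic polynomial having a periodic point of multiplier $e^{2\pi\ii\theta}$, where $\theta=[0;a_1,a_2,\cdots]$ is irrational. This point is either the center of a \textit{Siegel disk}, a Fatou component on which the return map is conjugate to a rotation, or a \textit{Cremer point}. The basic example is $P_\theta(z)=e^{2\pi\ii\theta}z+z^2$. Yoccoz's theorem \cite{Hub93} on the local connectivity of quadratic Julia sets leaves out these maps, together with the infinitely renormalizable ones.

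There are two classical obstructions (see \cite[\S\S18--19]{Mil06} and \cite[\S1]{DR12}). If the Julia set $J(P)$ is locally connected, then every Siegel disk is a Jordan domain. Moreover, by a theorem of Douady and Sullivan, $P$ then has no Cremer point, and each cycle of Siegel disks has the critical point on its boundary. Dezotti and Roesch asked whether these are the only obstructions \cite[Question 1.2]{DR12}: if a quadratic Siegel disk is bounded by a Jordan curve through the critical point, must the Julia set be locally connected?

The known positive results restrict the growth of $a_n$. Petersen proved that $J(P_\theta)$ is locally connected when $\theta$ is of \textit{bounded type}, i.e., $\sup_n a_n<\infty$ \cite{Pet96} (see \cite{Yam99} for another proof and \cite{Pet98} for higher periods). Petersen and Zakeri extended this to $\log a_n=O(\sqrt n)$ \cite{PZ04}, and Shen enlarged their class \cite{She18}. These proofs transfer local connectivity from a Blaschke product by surgery, and the arithmetic condition is what makes the surgery possible.

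Much more is known about the Siegel disk itself. For $\theta$ of sufficiently high type, Cheraghi \cite{Che22} and Shishikura--Yang \cite{SY24} proved that it is a Jordan domain, and that its boundary contains the critical point if and only if $\theta$ is a Herman number. Dudko and Lyubich obtained a priori bounds for quadratic Siegel disks which are uniform in $\theta$ \cite{DL22}, and Dudko and Lim recently extended them to the individual preimages of the disk \cite{DLi26}.

In another direction, Wang, Yang, Zhang and Zhang showed that a long iteration is weakly expanding on the outer side of a bounded type Siegel disk \cite{WYZZ25}. Yang, Zhang and Zhang carried this property over to entire functions and used it to obtain locally connected transcendental Julia sets \cite{YZZ25}. In this paper we prove the weak expansion property for quadratic polynomials without any condition on $\theta$, and use it to answer the question above.

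\subsection{Main results}

\begin{thm}\label{thm:main}
Let $P$ be a quadratic polynomial with a cycle of Siegel disks, of any period and any rotation number. Then $J(P)$ is locally connected if and only if these disks are Jordan domains and the critical point lies on the boundary of one of them.
\end{thm}

An irrational $\theta$ is a \textit{Herman number} if every analytic circle diffeomorphism with rotation number $\theta$ is analytically conjugate to a rotation. Every Diophantine number is a Herman number, and a periodic point with a Herman rotation number is the center of a Siegel disk. Together with \cite{Che22} or \cite{SY24}, Theorem \ref{thm:main} gives the sharp arithmetic condition in the high type class.

\begin{cor}\label{cor:high}
There is an integer $N$ such that the following holds whenever $a_n\geqslant N$ for all $n\geqslant1$. A quadratic polynomial with a cycle of multiplier $e^{2\pi\ii\theta}$, in particular $P_\theta$, has a locally connected Julia set if and only if $\theta$ is a Herman number.
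\end{cor}

For example, this covers Diophantine numbers for which $\log a_n$ grows exponentially.

\subsection{Idea of the proofs}

We follow the scheme of \cite{WYZZ25} and \cite{YZZ25}. We uniformize the exterior of the Siegel disk, pull back half hyperbolic neighborhoods of boundary arcs until they jump off the boundary, and use Petersen's observation \cite{Pet96} that the inverse map contracts the hyperbolic metric in a cone at the critical point. This leads to the weak expansion property (Theorem \ref{thm:weak}).

For unbounded type the Siegel disk is not a quasi-disk, so there is no quasi-Blaschke model. A small set in a fjord of the Siegel disk may also have a much larger preimage. We deal with this in three steps. First, we derive real bounds from the theorem of Dudko and Lyubich (Theorem \ref{thm:DL}), which is the only recent result used for Theorem \ref{thm:main}. Next, an area argument keeps the critical orbit from returning too close too early (Lemma \ref{lem:return}), and a combinatorial argument forces the pullbacks of the cone to re-enter a fixed cone at every scale (Proposition \ref{prop:cone1}). Finally, a first entry argument, in the spirit of \cite{Pet96} and \cite{Yam99}, shows that all pullbacks shrink.

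Real bounds for the external map, and counterparts of Propositions \ref{prop:cone1} and \ref{prop:cone2} for pseudo-bubbles, appear in \cite{DLi26}. There they are stated uniformly over bounded type, and the bubble estimates are proved in the near-degenerate regime. We need the estimates for cones of every opening and for the given $\theta$, and we give different, direct proofs.

\medskip
\noindent\textbf{Notations.}
Let $\BH$ be the upper half-plane, $\overline{\BH}=\BH\cup\R$ and $\D(a,r)=\{z:|z-a|<r\}$. We write $\|t\|=\dist(t,\Z)$. Hyperbolic diameter in $\BH$ is denoted by $\diam_{\BH}$. For holomorphic $h:\BH\to\BH$ we put $\|Dh(w)\|=|h'(w)|\im w/\im h(w)\leqslant1$. We write $A\lesssim B$ if $A\leqslant CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. For $w,w'\in\BH$, we write $w\approx w'$ if their hyperbolic distance is at most $C$. Unless stated otherwise, constants may depend on the polynomial and on the parameters $M$ and $\beta$ introduced below, but not on the scale or the inverse branch.

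\section{Weak expanding and the external model}\label{sec:model}

In this section we state the weak expansion property, rewrite it for a univalent self-map of $\BH$, and prove real bounds for this map.

\subsection{The weak expansion property}

In \S\S\ref{sec:model}--\ref{sec:pull}, $f(z)=z^2+c$ has a fixed Siegel disk $\Delta$ whose boundary is a Jordan curve containing $0$. We put $c_j=f^{\circ j}(0)$. By Carath\'eodory's theorem, $f|_{\overline\Delta}$ is conjugate to a rotation. Hence $\overline\Delta\cap(-\overline\Delta)=\{0\}$ and $\{c_j\}$ is dense in $\partial\Delta$.

\begin{thm}\label{thm:weak}
Let $V_0\subset\C\setminus\overline\Delta$ be a bounded Jordan disk, or a connected set of sufficiently small diameter. Then the diameters of the components of $f^{-n}(V_0)$ tend to zero uniformly as $n\to\infty$.
\end{thm}

The proof is completed in \S\ref{subsec:proof}.

\subsection{The external model}

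Let $\phi:\EC\setminus\overline\Delta\to\EC\setminus\overline\D$ be the conformal map fixing $\infty$ whose boundary extension sends $0$ to $1$. Then $\psi(w)=\phi^{-1}(e^{-2\pi\ii w})$ is a covering $\overline\BH\to\C\setminus\Delta$ of period $1$. Since $\psi$ runs clockwise along $\partial\Delta$, we write the multiplier as $e^{-2\pi\ii\theta}$ with $\theta\in(0,1)$. There is an increasing homeomorphism $x:\R\to\R$ such that
\[
x(0)=0,\qquad x(t+1)=x(t)+1,\qquad f(\psi(x(t)))=\psi(x(t+\theta)).
\]
Let $v=x(\theta)$, and let $\iv{a,b}$ denote the open interval with endpoints $x(a)$ and $x(b)$.

Lifting $\sqrt{\psi-c}$ through $\psi$, we obtain a continuous map $g:\overline\BH\to\overline\BH$ which is univalent on $\BH$ and satisfies
\[
f\circ\psi\circ g=\psi,\qquad g(w+2)=g(w)+1,\qquad \psi(g(w+1))=-\psi(g(w)).
\]
We choose the square root and the lift so that
\begin{equation}\label{equ:g}
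g(x(t))=x(t-\theta)\ \text{ for } t\in[\theta,\theta+1],\qquad g\big((v-1,v)\big)\subset\BH\setminus g(\BH).
\end{equation}
The last curve is a lift of $(-\partial\Delta)\setminus\{0\}$, and $g^{-1}(0)=\{v-1,v\}$. The function $g(w)-w/2$ is periodic and has a finite limit as $\im w\to\infty$. So there is $C_0$ such that
\begin{equation}\label{equ:half}
|g(w)-w/2|\leqslant C_0\quad\text{and}\quad \im g(w)\geqslant\tfrac12\im w,
\end{equation}
the second inequality by the maximum principle.

\begin{defi}
A \textit{branch of depth} $j\geqslant0$ is a map $h(w)=g^{\circ j}(w+k)$ with $k\in\Z$. An open interval $J$ disjoint from $v+\Z$ is sent by a branch of depth one either into $\R$ or into $\BH$. In the second case we say that $J$ \textit{jumps off}.
\end{defi}

The branches of depth $j$ are the lifts of the inverse branches of $f^{\circ j}$. Compositions and integer translates of branches are branches, and a branch of depth $j$ is a composition of $j$ branches of depth one, called its \textit{steps}. Put $CV_j=\{\theta,2\theta,\cdots,j\theta\}+\Z$. Induction on $j$ using \eqref{equ:g} gives the following.
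\begin{itemize}
\item[(B1)] Suppose $(a,b)\cap CV_j=\emptyset$. For each $\tau\in-j\theta+\Z$ there is a unique branch $h$ of depth $j$ with $h(x(t))=x(t+\tau)$ on $[a,b]$. Every branch of depth $j$ sending a point of $\iv{a,b}$ to $\R$ is one of these.
\item[(B2)] If $b-a<1$ and $(a,b)\cap CV_j\neq\emptyset$, then no branch of depth $j$ sends both $x(a)$ and $x(b)$ to $\R$.
\end{itemize}

Fix an arbitrary $M\geqslant2C_0+2$, and put
\[
Q=[-M,M]\times[0,M],\qquad Q'=[-M-1,M+1]\times[0,M].
\]
A \textit{box} is a horizontal translate of $Q$. By \eqref{equ:half}, every branch maps every box into a box, and the maps $g_0=g$ and $g_1=g(\cdot+1)$ send $Q'$ into $Q$.

\begin{prop}\label{prop:weak}
For any $\varepsilon>0$, every branch $h$ of sufficiently large depth satisfies $\diam h(Q)<\varepsilon$.
\end{prop}

This implies Theorem \ref{thm:weak}. Indeed, $\phi$ is uniformly continuous on bounded sets, and a bounded Jordan disk is a finite union of arbitrarily small connected sets. So in both cases $V_0$ has a lift contained in $Q$, if $M$ is large. Each component of $f^{-n}(V_0)$ then lies in $\psi(h(Q))$ for a branch $h$ of depth $n$.

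\subsection{Half hyperbolic neighborhoods and real bounds}

For an open interval $J$ and $0<\beta<\pi$, let $H_\beta(J)$ be the set of $w$ with $0<\im w\leqslant M$ from which $J$ is seen at an angle at least $\beta$. This is a \textit{half hyperbolic neighborhood} of $J$ in $\C_J=\C\setminus(\R\setminus J)$, cut at height $M$. For $\beta<\pi/2$ we also consider the \textit{cone}
\[
\Sigma_\beta=\{w:\ \beta\leqslant\arg w\leqslant\pi-\beta,\ 0<\im w\leqslant M\}.
\]
We use $\beta'$ for a positive constant depending on $\beta$, which may change from line to line. If a branch $h$ is real on $J$, it extends univalently to $\C_J$. The Schwarz lemma, Harnack's inequality and Koebe's theorem give, respectively:
\begin{itemize}
\item[(H1)] $h(H_\beta(J))\subset H_\beta(h(J))$.
\item[(H2)] If $w\in H_\beta(J)$, $w'\approx w$ and $\im w'\leqslant M$, then $w'\in H_{\beta'}(J)$. The same holds for cones.
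\item[(H3)] For $K=(y,y')$ put $w_K=y+\ii|K|$. If $K\subset J$ and both components of $J\setminus K$ have length $\gtrsim|K|$, then $h(w_K)\approx w_{h(K)}$ and $\|Dh(w_K)\|\asymp1$.
\end{itemize}

Let $p_n/q_n$ be the convergents of $\theta$, and put $\epsilon_n=q_n\theta-p_n$ and $\ell_n=|\epsilon_n|$. We only consider $n\geqslant n_0$, where $4\ell_{n_0}<\|\theta\|$. We use the following standard facts freely. The signs of $\epsilon_n$ alternate, $\ell_n\geqslant\ell_{n+1}+\ell_{n+2}$ and $q_{n+2}\geqslant q_{n+1}+q_n$. We have $\|j\theta\|\geqslant\ell_n$ for $0<|j|<q_{n+1}$. The gaps of $CV_{q_{n+1}}$ are shorter than $2\ell_n$. For $j<q_n+q_{n+1}$, no point of $CV_j$ lies strictly between $\epsilon_n$ and $\epsilon_{n+1}$.

Define
\[
\lambda_n(t)=x(t+\ell_n)-x(t),\qquad w_n(t)=x(t)+\ii\lambda_n(t),\qquad r_n=|\psi(w_n(0))|,
\]
and $\sigma(w)=|\psi'(w)|\im w$. At bounded height, Koebe's theorem shows that $\log\sigma$ is Lipschitz for the hyperbolic metric and that $\sigma(w)\lesssim\dist(\psi(w),\overline\Delta)\leqslant|\psi(w)|$. The \textit{real bounds} are the inequalities
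\begin{equation}\label{equ:real}
\lambda_n(s)\leqslant C_1\lambda_n(t)\quad\text{whenever }|s-t|\leqslant\ell_n\text{ and } n\geqslant n_0.
\end{equation}
Since $2\ell_{n+2}<\ell_n$, they imply that
\begin{equation}\label{equ:decay}
\lambda_{n+2}(t)\leqslant\tfrac{C_1}{1+C_1}\,\lambda_n(t).
\end{equation}

\begin{lem}\label{lem:track}
Suppose that \eqref{equ:real} holds. Then, with constants depending only on $C_1$:
\begin{enumerate}
\item if a branch satisfies $h(x(s))=x(s+\tau)$ for $|s-t|\leqslant2\ell_n$, then $h(w_n(t))\approx w_n(t+\tau)$ and $\|Dh(w_n(t))\|\asymp1$;
\item $g(w_n(\theta))\approx w_n(0)\approx g(w_n(\theta)-1)$ and $r_n\asymp\sigma(w_n(0))$;
\item let $w=w_n(t)$ and let $j\in[1,q_{n+1}]$ be the least positive integer with $\|t-j\theta\|\leqslant2\ell_n$. Then some branch $h$ of depth $j$ satisfies $h(w)\approx w_n(0)$ and $\|Dh(w)\|\asymp1$, and
\[
\dist\big(\psi(w),\{c_1,\cdots,c_j\}\big)\asymp\sigma(w).
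\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is (H3). Applying it to $g$ with $t=\theta+2\ell_n$, and to $g(\cdot-1)$ with $t=\theta-2\ell_n$, gives the first assertion of (b). The map $\psi$ takes opposite values at $g(w_n(\theta))$ and $g(w_n(\theta)-1)$. Hence $r_n\lesssim\sigma(w_n(0))$, and (b) follows.

In (c), the interval $[t-2\ell_n,t+2\ell_n]$ misses $CV_{j-1}$. By (a), a branch of depth $j-1$ sends $w$ to a point $w'\approx w_n(\theta+2\ell_n)$, with hyperbolic derivative $\asymp1$. By (a) and Koebe's theorem, $\|Dg(w')\|\asymp1$. Composing with $g$ gives $h$. Now suppose that $\D(\psi(w),R)$ contains none of $c_1,\cdots,c_j$. On this disk $f^{\circ j}$ has an inverse branch $F$ with $F\circ\psi=\psi\circ h$ near $w$, and $F$ omits $0$. We have
\begin{equation}\label{equ:der}
|F'(\psi(w))|\,\sigma(w)=\|Dh(w)\|\,\sigma(h(w))\asymp r_n\asymp|F(\psi(w))|.
\end{equation}
The one-quarter theorem gives $R\lesssim\sigma(w)$. The opposite bound holds because $c_i\in\overline\Delta$.
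\end{proof}

If $\theta$ is of bounded type, then the standing assumption on $f$ holds \cite{Dou87}, and we have the following result (see also \cite[\S2.1]{DLi26}).

\begin{thm}[{Dudko--Lyubich, \cite[Theorem 1.1]{DL22}}]\label{thm:DL}
There is an absolute constant $\mathbf K$ with the following property. Let $\theta$ be of bounded type, $I=\iv{t,t+\ell_n}$ and $3I=\iv{t-\ell_n,t+2\ell_n}$. Then the curves in $\EC\setminus\overline\Delta$ joining $\psi(I)$ to $\partial\Delta\setminus\psi(3I)$ form a family of extremal width at most $\mathbf K$.
\end{thm}

\begin{prop}\label{prop:real}
The real bounds \eqref{equ:real} hold for $f$, whatever its rotation number.
\end{prop}

\begin{proof}
\textit{Step 1. Bounded type}. By \eqref{equ:half}, $g'\geqslant1/2$ on $(v,v+1)$. So the circle map $T:x(t)\mapsto x(t-\theta)$ of $\R/\Z$ shortens arcs by a factor at most $2$. The arcs $3I$ and $T(3I)$ are disjoint, so the complement of $3I$ has length at least $|I|/2$. Let $J$ be a component of $3I\setminus I$. The half-circles about the midpoint of $J$ with radii between $|J|$ and $|I|/2$ join $I$ to that complement. Theorem \ref{thm:DL} gives $|I|\leqslant2e^{\pi\mathbf K}|J|$. Hence \eqref{equ:real} holds with an absolute constant.

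\medskip
\textit{Step 2. Convergence of the disks}. Take bounded type numbers $\theta_k\to\theta$ and mark the corresponding objects by the index $k$. Then $f_k\to f$. After passing to a subsequence, $\phi_k^{-1}$ converges to a univalent map, and $\sigma_k\to\sigma_\infty$ locally uniformly in $\BH$. By finiteness of area, $\sigma_\infty(w)\to0$ as $\im w\to0$.

Consider the curves $t\mapsto w_{n,k}(t)$. By \eqref{equ:decay}, their heights are uniformly small for large $n$. For fixed $n$, their heights are bounded below independently of $k$, by \eqref{equ:real}. Given $\varepsilon>0$, choose $n$ large and then $k$ large. By Lemma \ref{lem:track}(c), the closed curve $t\mapsto\psi_k(w_{n,k}(t))$ lies within $\varepsilon$ of the first $q_{n+1}$ points of the critical orbit of $f_k$, hence within $2\varepsilon$ of $\partial\Delta$. This curve surrounds $\overline\Delta_k$, so $\limsup\overline\Delta_k\subset\overline\Delta$. Also $\partial\Delta\subset\liminf\overline\Delta_k$, because $\{c_j\}$ is dense in $\partial\Delta$. By the kernel theorem, after a real translation of the coordinate used for $f_k$, we have $\psi_k\to\psi$ locally uniformly in $\BH$.

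\medskip
\textit{Step 3. Convergence of the circle maps}. Passing to a further subsequence, we may assume that $v_k\to v_\infty$ and that integer translates of $g_k$ converge in $\BH$ to a branch of depth one for $f$. By reflection and normality they also converge on $(v_\infty,v_\infty+1)$, and the limit is real there. By \eqref{equ:g}, $v_\infty\in v+\Z$. Thus $T_k\to T$ at every point of $\R/\Z$ other than $v$. As these maps are homeomorphisms, the convergence is uniform. By Step 1, the arcs between $y$ and $T_k^{\pm q_n}(y)$ have uniformly comparable lengths. This passes to the limit and gives \eqref{equ:real}.
\end{proof}

\section{Geometry near the critical point}

In this section we show that an interval which jumps off carries its half hyperbolic neighborhoods into a cone. Then we estimate the close returns of the critical point in the Euclidean metric.

\subsection{Consecutive scales and cones}

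\begin{lem}\label{lem:scales}
If $|j|\leqslant3q_{n+1}$, then $\lambda_{n+1}(j\theta)\asymp\lambda_n(j\theta)$.
\end{lem}

\begin{proof}
By \eqref{equ:real} we may assume that $1\leqslant j\leqslant q_{n+1}$. Put $t=j\theta$ and $u=x(t)$. By (B1), there are branches $h_\pm$ of depth $q_{n+1}$ with $h_\pm(x(s))=x(s-\epsilon_{n+1})$ for $s$ between $t$ and $t\pm\ell_n$. They are distinct by (B2). By \eqref{equ:real},
\[
\frac{h_\pm(x(s))-u}{x(s)-u}\asymp1\quad\text{when }2\ell_{n+1}\leqslant\pm(s-t)\leqslant\ell_n.
\]
Fix a large constant $L$, then a larger constant $C$, and put $y_1=C\lambda_{n+1}(t)$ and $y_2=\lambda_n(t)/C$. For $y_1\leqslant y\leqslant y_2$, the image of $u\pm(y,Ly)$ under $h_\pm$ has length $\asymp y$ and distance $\asymp y$ from $u$. So $h_\pm(u+\ii y)\approx u+\ii y$ by (H3).

Suppose that $\Lambda=\log(y_2/y_1)$ is large. The radial segments of
\[
S=\{u+ye^{\ii\varphi}:\ y_1<y<y_2,\ \pi/6<\varphi<5\pi/6\}
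\]
form a family of extremal width $2\pi/(3\Lambda)$. The sets $h_+(S)$ and $h_-(S)$ are disjoint, since they are the images of disjoint integer translates of $S$ under one univalent map. The image of each segment joins $\{|w-u|\leqslant C'y_1\}$ to $\{|w-u|\geqslant y_2/C'\}$ in $\BH$, for a constant $C'$. Therefore
\[
\frac{4\pi}{3\Lambda}\leqslant\frac{\pi}{\Lambda-2\log C'},
\]
which gives $\Lambda\leqslant8\log C'$.
\end{proof}

In particular, every point of $\Sigma_\beta$ is at bounded hyperbolic distance from some $w_n(0)$. By Lemma \ref{lem:track}(b),
\begin{equation}\label{equ:john}
r_{n+1}\asymp r_n,\qquad\text{and}\qquad|\psi(w)|\asymp\sigma(w)\asymp\dist(\psi(w),\overline\Delta)\ \text{ on }\Sigma_\beta.
\end{equation}

\begin{lem}\label{lem:cone}
There is $\beta_0>0$ such that $g([v-1,v]\times[0,M])\subset\Sigma_{\beta_0}\cup\{0\}$. Moreover, the following hold for every $\beta$.
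\begin{enumerate}
\item If $J$ jumps off under a branch $h$ of depth one, then $h(H_\beta(J))\subset\Sigma_{\beta'}+k$. Here $k\in\Z$ is the common image of the two points of $v+\Z$ adjacent to $J$.
\item There is $\mu<1$ such that $\|Dg(w)\|\leqslant\mu$ whenever $g(w)\in\Sigma_\beta$.
\item For every $\varepsilon>0$ there is $\varepsilon'>0$ such that, if $w,w'\in\Sigma_\beta$ and $|\psi(w')|\geqslant\varepsilon|\psi(w)|$, then $\im w'\geqslant\varepsilon'\im w$.
\end{enumerate}
\end{lem}

\begin{proof}
For $y>0$ put $\gamma_+(y)=g(v+\ii y)$ and $\gamma_-(y)=g(v-1+\ii y)$. These disjoint curves join $0$ to $\infty$. They lie in a sector $\beta_0\leqslant\arg w\leqslant\pi-\beta_0$, and $\gamma_+(y)\approx\gamma_-(y)$. For small $y$ this follows from Lemma \ref{lem:track}(b), since $v+\ii y\approx w_n(\theta)$ for some $n$ by Lemma \ref{lem:scales}. For the other $y$ it follows from \eqref{equ:half}.

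Let $W$ be the domain in this sector bounded by $\gamma_\pm$. The set $g((v-1,v)\times[0,\infty))$ is connected, misses $\partial W$ and meets $W$ near $\infty$. So it lies in $W$, which proves the first assertion.

For (a) we may assume that $h=g$ and $J\subset(v-1,v)$. A point of $H_\beta(J)$ outside the half-strip over $[v-1,v]$ is at bounded hyperbolic distance from one of its sides, so (a) follows. The curve $g((v-1,v))$ lies in $W$, tends to $0$ and misses $g(\BH)$. Thus every point of $\Sigma_\beta$ is at bounded hyperbolic distance from a value omitted by $g$. This gives (b).

For (c), let $G$ be the subharmonic function on $\C$ which vanishes on $\overline\Delta$ and satisfies $G(\psi(w))=\im w$. Put $G^*(z)=\max\{G(z),G(-z)\}$. Since $\psi\circ\gamma_-=-\psi\circ\gamma_+$, we have $G(-\psi(w))\lesssim\im w$ on $\partial W$ and near $\infty$. By the maximum principle,
\[
G^*(\psi(w))\asymp\im w\quad\text{on }\overline W.
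\]
The lift of $(-\overline\Delta)\setminus\{0\}$ containing $g((v-1,v))$ misses $\partial W$, so it lies in $W$. It follows that $\psi(\overline W)\cup(-\psi(\overline W))=\C$. By \eqref{equ:john} and Harnack's inequality, on any bounded set we have $G^*(z')\gtrsim G^*(z)$ whenever $|z'-z|/|z|$ is small enough.

Let $m(r)=\max_{|z|=r}G^*(z)$, which is increasing in $r$. Chaining the last inequality gives $G^*(z)\asymp m(|z|)$ and $m(r/2)\asymp m(r)$ for bounded $z$ and $r$. Comparing $w\in\Sigma_\beta$ with a point of $\gamma_+$ of the same height, we obtain $\im w\asymp m(|\psi(w)|)$. This proves (c).
\end{proof}

\subsection{Close returns of the critical point}

\begin{lem}\label{lem:return}
We have $|c_p|\gtrsim r_n$ for all $1\leqslant p\leqslant q_n$.
\end{lem}

\begin{proof}
Let $N=q_n$. We shall choose a large integer $L$ and a large number $R$, both independent of $n$. Until they are fixed, the implicit constants do not depend on them.

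\medskip
\textit{Step 1. An annulus without critical values}. Let $E=\{c_1,\cdots,c_{2LN}\}$. The hyperbolic area of $S=\C\setminus E$ is less than $4\pi LN$. There is $s=s(L)$ such that $\|i\theta\|>2\ell_k$ for $0<i\leqslant2LN$ and $k\geqslant n+s$. Consider the points $w=w_k(j\theta)$ with $k\geqslant n+s$ even and $LN<j\leqslant2LN$. By \eqref{equ:real} and \eqref{equ:decay}, they are uniformly separated in $\BH/\Z$. So the disks $\D(\psi(w),\kappa\sigma(w))$ are pairwise disjoint and lie in $S$, for a constant $\kappa>0$.

Among the disks given by the first $m$ values of $k$, one has hyperbolic area at most $4\pi/m$ in $S$. Fix the corresponding $k$ and $j$, and put $z=\psi(w)$ and $\sigma=\sigma(w)$. By Lemma \ref{lem:track}(c), there is $a\in E$ with $|z-a|\asymp\sigma$. If a point $a'\in E$ belonged to
\[
A=\{\zeta:\ \sigma/R\leqslant|\zeta-a|\leqslant R\sigma\},
\]
then comparison with $\C\setminus\{a,a'\}$ would bound this area from below in terms of $R$. So $A\cap E=\emptyset$ if $m=m(R)$ is large. Note that $k-n$ is bounded in terms of $L$ and $R$.

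\medskip
\textit{Step 2. The pullback has bounded degree}. By Lemma \ref{lem:track}(c) and \eqref{equ:der}, there is $\tilde z\in f^{-j}(z)$ with $|\tilde z|\asymp r_k$ and $|(f^{\circ j})'(\tilde z)|\asymp\sigma/r_k$. For $0\leqslant i\leqslant j$ and $|z-a|/\sigma<\rho\leqslant R$, let $U_i(\rho)$ be the component of $f^{-(j-i)}(\D(a,\rho\sigma))$ containing $f^{\circ i}(\tilde z)$. Let $d$ be the degree of $f^{\circ j}$ on $U_0(R)$. As $A$ contains no critical value of $f^{\circ j}$, each $U_i(R)\setminus\overline{U_i(\rho)}$ with $\rho<R$ is an annulus, and it covers its round image with degree at most $d$.

The function $\Psi(u)=f^{-j}(a+(z-a)e^u)$ with $\Psi(0)=\tilde z$ is univalent for $|u|<\min\{\pi d,\frac12\log R\}$. It omits $0$, since $c_j\notin A$, and $|\Psi'(0)|\asymp r_k\asymp|\Psi(0)|$. By the one-quarter theorem, this minimum is bounded. So for large $R$ we have $d\leqslant d_*$, where $d_*$ is independent of $L$ and $R$. We fix $L$ with $2^L>d_*$.

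Put $U_i=U_i(\sqrt R)$. We fix $R$ so large that
\begin{itemize}
\item[(i)] $U_0\supset\D(0,r_k)$; and
\item[(ii)] if $i<j$ and $0\notin U_i$, then $\diam U_i\leqslant\dist(0,U_i)$.
\end{itemize}
For (i), the set $\Psi(\D)$ contains $\tilde z$, has diameter $\gtrsim r_k$, and is surrounded in $U_0$ by an annulus whose modulus tends to infinity with $R$. For (ii), we have $0\notin U_i(R)$ because $c_{j-i}\notin A$, and $U_i(R)\setminus\overline{U}_i$ has large modulus.

\medskip
\textit{Step 3. The conclusion}. Suppose that $|c_p|<r_k/3$ for some $p\leqslant N$. We claim that $0\in U_{ip}$ for $0\leqslant i\leqslant L$. This holds for $i=0$. If it holds for some $i<L$, then $c_p\in U_{(i+1)p}$. If this domain did not contain $0$, it would lie in $U_0$ by (i) and (ii). Then $f^{\circ(i+1)p}(U_0)\subset U_0$, which is impossible as $0\in J(f)$. This proves the claim. It implies that $d\geqslant2^L$, a contradiction. Hence $|c_p|\geqslant r_k/3$, and $r_k\asymp r_n$ by \eqref{equ:john}.
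\end{proof}

\section{Pulling backs and the proof of Theorem \ref{thm:weak}}\label{sec:pull}

In this section we first locate the points of a pulled back box which lie outside a cone. Next we control all pullbacks of cones, and finally we prove Proposition \ref{prop:weak}.

Let $\Phi_j$ be the branch of depth $j$ with $\Phi_j(0)\in\iv{-\frac12,\frac12}$. Thus
\begin{equation}\label{equ:Phi}
\Phi_{q_{n+1}}(x(t))=x(t-\epsilon_{n+1})\quad\text{for $t$ between $\epsilon_n$ and $\epsilon_{n+1}$}.
\end{equation}
Replacing $f$ by its complex conjugate reflects the model in the imaginary axis. So each statement below has a mirror image, and for any given $n$ we may assume that $\epsilon_n<0$.

\subsection{Pullbacks of boxes near the real line}

\begin{lem}\label{lem:low}
For every $\delta>0$ there are $j$ and $\eta>0$ with the following property. If $B$ is a box and $h$ is a branch of depth at least $j$, then any two points of $h(B)$ of height less than $\eta$ are at distance less than $\delta$.
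\end{lem}

\begin{proof}
It suffices to consider depth exactly $j$. By \eqref{equ:g}, if a step sends $x(s),x(s')$ to $x(t),x(t')$ with $t<t'$, then $s\in t+\theta+\Z$ and
\[
s'-s\geqslant t'-t+\sharp\big(\Z\cap(t,t')\big).
\]
Take two real points of $h(B)$ at distance at least $\delta/2$, and follow them back through the steps of $h$. Since the rotation is minimal, the last term is nonzero at a set of steps whose gaps are bounded in terms of $\delta$. For large $j$ this contradicts the bounded width of $B$. So the real points of $h(B)$ are within $\delta/2$ of each other. For fixed $j$, the sets $h(B)$ form a compact family modulo integer translations, because $g$ is continuous on $\overline\BH$. This gives $\eta$.
\end{proof}

Define
\[
J_k=\iv{\ell_{k+1},\,\ell_k+\ell_{k+1}}\quad\text{and}\quad K_k=\big[x(\ell_{k+1}+\ell_{k+4}),\,x(\ell_k+\ell_{k+3})\big]\subset J_k.
\]
The intervals $K_k$ tile a right neighborhood of $0$. Suppose that $\epsilon_{k+1}>0$. Then the interval $(\ell_{k+1}-\ell_k,\ell_{k+1}+\ell_k)$ contains $0$ and misses $CV_{q_{k+1}-1}$. So $J_k$ stays real until the last step of $\Phi_{q_{k+1}}$, where it jumps off. By (H1) and Lemma \ref{lem:cone}(a),
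\begin{equation}\label{equ:jump}
\Phi_{q_{k+1}}(H_\beta(J_k))\subset\Sigma_{\beta'}\quad\text{if }\epsilon_{k+1}>0.
\end{equation}

\begin{lem}\label{lem:shape}
There are $\beta_1\in(0,\beta_0)$, $b_0>0$ and integers $j_0,k_0$ such that the sets
\[
R_k=\{w\in\BH:\ \re w\in K_k,\ \arg w<\beta_1\},\qquad k\geqslant k_0,
\]
have the following properties.
\begin{enumerate}
\item If a branch $h$ of depth at most $q_{k+1}$ maps an interval $J$ onto $J_k$, then $R_k\subset h(H_{\pi-\beta_0/2}(J))$. In particular, $R_k\subset H_{\pi/2}(J_k)$.
\item Let $h$ be a branch of depth $j\geqslant j_0$, and $B$ a box with $x(b)\in h(B)$ for some $b\in(0,b_0)$. Then each $z\in h(B\cap\BH)\setminus\Sigma_{\beta_1}$ lies in some $R_k$. If $b<\ell_{k+1}$ and $q_{k+1}+j_0\leqslant j$ for this $k$, then $\epsilon_{k+1}>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $K\subset J$ be the preimage of $K_k$. Modulo $1$, the endpoints of $J$ have the form $x(i\theta)$ with $|i|\leqslant3q_{k+1}$. In the coordinate $t$, the interval $J$ has length $\ell_k$, while $K$ and both components of $J\setminus K$ have length at least $\ell_{k+4}$. By Lemma \ref{lem:scales} and \eqref{equ:real}, all three parts have Euclidean length $\asymp|J|$. The same is true for $K_k\subset J_k$. Hence $|h'|\asymp|J_k|/|J|$ on $K$.

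For a small constant $\kappa$, the upper half-disks of radius $\kappa|J|$ centered on $K$ lie in $H_{\pi-\beta_0/2}(J)$. By Koebe's theorem, their images contain upper half-disks of radius $\asymp|J_k|$ about all points of $K_k$. Since $\max K_k\lesssim|J_k|$, part (a) holds for all small $\beta_1$.

(b) For small $\delta_0>0$, the set $\{w\in\overline\BH:0<|w|<\delta_0\}\setminus\Sigma_{\beta_0}$ has a left and a right component. We first show the following.
\begin{itemize}
\item[($*$)] If $\delta_0$ is small and the depth of $h$ is large, then $h(B)$ does not meet both components.
\end{itemize}
Write $h=g\circ h_1$. The $g$-preimages of points near $0$ are near $v$ or $v-1$. A point $u$ near $v$ is sent into $\Sigma_{\beta_0}\cup\{0\}$ if $\re u\leqslant v$. If $\re u>v$, it is sent to the side of $\gamma_+$ which contains the positive axis. So the preimages of the left component are near $v-1$. Likewise, those of the right component are near $v$. Now ($*$) follows from Lemma \ref{lem:low} applied to $h_1$.

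Choose $k_0$ so that $|x(\pm2\ell_{k_0})|<\delta_0$. By Lemma \ref{lem:low}, $z$ is as close to $0$ as we wish if $\beta_1$ and $b_0$ are small and $j_0$ is large. By ($*$), $z$ lies on the same side as $x(b)$. So $z\in R_k$ for some $k\geqslant k_0$.

Suppose that $b<\ell_{k+1}$, $q_{k+1}+j_0\leqslant j$ and $\epsilon_{k+1}<0$. By \eqref{equ:Phi}, $\Phi_{q_{k+1}}$ sends $x(t)$ to $x(t+\ell_{k+1})$ for $t\in[-\ell_{k+1},\ell_k]$. By (B1) we can write $h=\Phi_{q_{k+1}}\circ h_2$, where $h_2$ has depth at least $j_0$ and $x(b-\ell_{k+1})\in h_2(B)$. This point lies in the left component. By (a) and univalence, $h_2(B)$ also meets $H_{\pi-\beta_0/2}(\iv{0,\ell_k})$, which lies in the right component. This contradicts ($*$).
\end{proof}

\subsection{Pullbacks of cones}

We first follow a cone while its vertex stays on the real line.

\begin{prop}\label{prop:cone1}
If $j\geqslant q_n$, then the curve $\Phi_j(\ii[\lambda_n(0),M])$ has bounded hyperbolic length. Consequently, if $q_n\leqslant j\leqslant q_{n+1}$ and $I$ is either of the intervals $\iv{0,\pm\ell_{n+1}}$, then
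\begin{equation}\label{equ:cone1}
\Phi_j(\Sigma_\beta)\subset H_{\beta'}(\Phi_j(I)).
\end{equation}
In particular, $\diam\Phi_j(\Sigma_\beta)\to0$ as $j\to\infty$.
\end{prop}

\begin{proof}
Let $m$ be large and let $w=\ii y$ with $|\iv{\epsilon_{m-1},\epsilon_m}|<y\leqslant M$. We claim that
\begin{equation}\label{equ:claim}
\Phi_i(w)\in\Sigma_{\beta_*}\quad\text{for some }i\in[q_m,q_{m+1}],
\end{equation}
where $\beta_*>0$ is a constant. Assume that $\epsilon_m<0$ and put $z=\Phi_{q_m}(w)$. If $z\in\Sigma_{\beta_1}$ we are done. Otherwise, note that $\Phi_{q_m}$ maps $\iv{\epsilon_{m-1},\epsilon_m}\subset Q$ onto $\iv{0,\ell_{m-1}+\ell_m}$. So Lemma \ref{lem:shape}(b) applies with any $b<\ell_m$, and $z\in R_k$ for some $k$.

If $k\geqslant m-1$, then $J_k=\Phi_{q_m}(J)$ with $J\subset\iv{\epsilon_{m-1},\epsilon_m}$. Lemma \ref{lem:shape}(a) gives $w\in H_{\pi/2}(J)$, contrary to the choice of $y$. So $k\leqslant m-2$. If $\epsilon_{k+1}<0$, then $k+1\leqslant m-2$ by parity, so $q_{k+1}+j_0\leqslant q_m$. This is excluded by Lemma \ref{lem:shape}(b). Therefore $\epsilon_{k+1}>0$. Since $\Phi_{q_m}(0)=x(\ell_m)\in\iv{0,\epsilon_{k+1}}$, we have
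\[
\Phi_{q_m+q_{k+1}}=\Phi_{q_{k+1}}\circ\Phi_{q_m}.
\]
As $q_m+q_{k+1}\leqslant q_{m+1}$, the claim follows from \eqref{equ:jump}.

If $y\geqslant\lambda_l(0)$, then by \eqref{equ:decay} the claim applies to every $m\geqslant l+C$, for a constant $C$. Each time $i$ in \eqref{equ:claim} arises from at most two values of $m$. By Lemma \ref{lem:cone}(b) and the chain rule, $\|D\Phi_j(\ii y)\|\lesssim\mu^{(n-l)/2}$ for $l\leqslant n$. The segments $\ii[\lambda_l(0),\lambda_{l-1}(0)]$ have bounded hyperbolic length by Lemma \ref{lem:scales}. Summing over $l$ proves the first assertion.

Finally, $\Phi_j$ is real on $I$, and $I$ is seen at a definite angle from each point of $\ii(0,\lambda_n(0)]$. The cone $\Sigma_\beta$ lies within bounded hyperbolic distance of $\ii(0,M]$. So \eqref{equ:cone1} follows from (H1) and (H2).
\end{proof}

\begin{prop}\label{prop:cone2}
If $h$ is a branch with $h(0)\notin\R$, then $\diam_{\BH}h(\Sigma_\beta)\lesssim1$.
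\end{prop}

\begin{proof}
By the Schwarz lemma, we may assume that $0$ leaves $\R$ at the last step of $h$, and it suffices to bound $\diam_{\BH}h(\ii(0,M])$. Let $j$ be the depth of $h$, and let $n\geqslant n_0$ be minimal with $j\leqslant q_{n+1}$. Then $h(\ii[\lambda_n(0),M])$ has bounded hyperbolic length. This is clear if $n=n_0$, and otherwise it follows from Proposition \ref{prop:cone1} applied to $\Phi_{j-1}$.

The interval $\iv{-\ell_{n+1},\ell_{n+1}}$ stays real until the last step, where it jumps off. By Lemma \ref{lem:cone}(a), $h(\ii(0,\lambda_n(0)])$ lies in an integer translate of a fixed cone. By Lemma \ref{lem:return} and \eqref{equ:john}, there is a constant $\kappa>0$ such that $\D(0,2\kappa r_n)$ contains none of $c_1,\cdots,c_j$. By Lemma \ref{lem:cone}(c), there is a constant $\kappa'\in(0,1)$ such that $\psi$ maps the segment $\ii(0,\kappa'\lambda_n(0)]$ into $\D(0,\kappa r_n)$.

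On this segment $\psi\circ h=F\circ\psi$, where $F$ is an inverse branch of $f^{\circ j}$ on $\D(0,2\kappa r_n)$. Since $F$ is univalent and omits $0$, the modulus $|\psi\circ h|$ varies by a bounded factor along the segment. By Lemma \ref{lem:cone}(c), so does $\im h$. Hence the image of the segment has bounded hyperbolic diameter. The remaining segment $\ii[\kappa'\lambda_n(0),\lambda_n(0)]$ has bounded hyperbolic length.
\end{proof}

Put
\[
I_n=\iv{0,-\epsilon_n}\quad\text{and}\quad N_n=q_{n-2}+q_{n-1}+q_n.
\]
The sets in the next lemma play the role of the critical puzzle pieces in \cite{Pet96}.

\begin{lem}\label{lem:piece}
There is $\beta_2>0$ such that the following holds for all large $n$. If $B$ is a box, $h$ is a branch of depth $N_n$ and $h(B)\cap I_n\neq\emptyset$, then
\[
h(B)\subset\overline{\Sigma_{\beta_2}\cup H_{\beta_2}(I_n)}.
\]
\end{lem}

\begin{proof}
We prove this for the index $n+1$, assuming that $\epsilon_n<0<\epsilon_{n+1}$. The branch $\Phi=\Phi_{q_{n+1}}$ maps $I=\iv{0,\ell_{n+1}}$ onto $I_{n+1}$. By (B1), $h=\Phi\circ h_1$, where $h_1$ has depth $q_{n-1}+q_n$ and $h_1(B)$ meets $I$. By Lemma \ref{lem:shape}(b), each $z\in h_1(B\cap\BH)$ falls under one of three cases.

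Case (1). $z\in\Sigma_{\beta_1}$. Then $\Phi(z)\in H_{\beta'}(I_{n+1})$ by \eqref{equ:cone1}.

Case (2). $z\in R_k$ with $k\geqslant n$. Then
\[
z\in H_{\pi/2}(\iv{0,\ell_n+\ell_{n+1}})\subset H_{\pi/4}(I)\cup H_{\pi/4}(J_n).
\]
So $\Phi(z)\in H_{\pi/4}(I_{n+1})\cup\Sigma_{\beta'}$ by (H1) and \eqref{equ:jump}.

Case (3). $z\in R_k$ with $k<n$ and $\epsilon_{k+1}>0$. Write $\Phi=h_2\circ\Phi_{q_{k+1}}$. Since $\epsilon_{n+1}\in(0,\ell_{k+1})$ and $\Phi(0)\in\R$, (B2) shows that $h_2(0)=\Phi(x(\ell_{k+1}))$ is not real. By \eqref{equ:jump} and Proposition \ref{prop:cone2}, $\Phi(H_{\pi/2}(J_k))$ has bounded hyperbolic diameter. By \eqref{equ:real}, the highest point of $H_{\pi/2}(J_k)$ lies in a fixed cone. So $\Phi(z)\in H_{\beta'}(I_{n+1})$ by \eqref{equ:cone1} and (H2).

The lemma follows by taking closures.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weak}}\label{subsec:proof}

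\begin{proof}[Proof of Proposition \ref{prop:weak}]
Every branch is an integer translate of a composition of the maps $g_0$ and $g_1$, which send $Q'$ into $Q$. For a sequence $(e_i)_{i\geqslant1}$ in $\{0,1\}$, put
\[
h_{a,b}=g_{e_{a+1}}\circ\cdots\circ g_{e_b}\quad\text{and}\quad X_a=\bigcap_{b>a}h_{a,b}(Q).
\]
The sets $X_a$ are continua, and $h_{a,b}(X_b)=X_a$. Suppose that the proposition fails. By K\"onig's lemma, there is a sequence for which $X_0$, and hence every $X_a$, is not a point. We reach a contradiction in four steps.

\medskip
\textit{Step 1. No $X_a$ meets the real line}. Otherwise, after shifting the sequence, there are points $x(t_a)\in X_a$ with $h_{a,a+1}(x(t_{a+1}))=x(t_a)$ for all $a\geqslant0$. Then $t_a\in t_0+a\theta+\Z$. After another shift, no $t_a$ is an integer.

Given a large $n_1$, let $a$ be the least index such that $x(t_a)\in I_n+k$ for some $n\geqslant n_1$ and $k\in\Z$. Then $a<q_{n+1}$, since otherwise $x(t_{a-q_{n+1}})\in(I_n\cup I_{n+1})+\Z$. By (B1), applied to $(-\ell_n,\ell_n)$, the branch $h_{0,a}(\cdot+k)$ is an integer translate of $\Phi_a$. Lemma \ref{lem:piece} and (H1) give
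\[
\diam X_0\leqslant\diam\Phi_a(\Sigma_{\beta_2})+\diam H_{\beta_2}(\Phi_a(I_n)).
\]
As $n_1\to\infty$ we have $a\to\infty$. The first term tends to zero by Proposition \ref{prop:cone1}, and the second by the uniform continuity of $x$. This is a contradiction.

\medskip
\textit{Step 2. Visits}. By Step 1 and the Schwarz lemma, $D_a=\diam_{\BH}X_a$ is finite and nondecreasing. We claim that it is bounded. This is clear if a subsequence of the $X_a$ stays away from $\R$. So we assume that $\dist(X_a,\R)\to0$.

There are finitely many compositions of a given length $\tau$. Hence $h_{a,a+\tau}(Q)$ meets $\R$ for all large $a$, which gives a real orbit segment of length $\tau$ in $Q$. Call $(a,n)$ a \textit{visit} if $h_{a,a+N_n}(Q)$ meets $I_n+\Z$. By minimality of the rotation, for each $n$ there are visits $(a,n)$ with arbitrarily large $a$.

Fix $m$. By Step 1, there are $m<m_1<m_2$ such that
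\begin{equation}\label{equ:off}
h_{m,m_1}(Q)\subset\BH\quad\text{and}\quad h_{m_1,m_2}(Q)\subset\BH.
\end{equation}
Choose a large $n_1$ with $N_{n_1}>m_2$. Among the visits $(a,n)$ with $a\geqslant m_1$ and $n\geqslant n_1$, take one with $a$ minimal. Let $I=I_n+k$ be an interval met by $h_{a,a+N_n}(Q)$. Since $N_n\leqslant q_n+q_{n+1}$, the interval $I$ contains no point of $x(-i\theta)+\Z$ with $0\leqslant i<N_n$. By (B1), $\overline I$ is the image under $h_{a,a+N_n}$ of an interval in $Q'$. Therefore
\begin{equation}\label{equ:nest}
h_{i,a}(\overline I)\subset h_{i,a+N_n-1}(Q)\subset Q\quad\text{for all }i\leqslant a.
\end{equation}
In particular, $h_{m_1,a}(I)\subset\BH$ by \eqref{equ:off}.

\medskip
\textit{Step 3. Jumping off}. Apply $g_{e_a},g_{e_{a-1}},\cdots,g_{e_{m_1+1}}$ to $I$ in turn. At each of the first $q_{n+1}-1$ steps, the interval either stays real or jumps off as a whole. Suppose that it does not jump off at any of these steps. Since $h_{m_1,a}(I)\subset\BH$, we must have $a':=a-q_{n+1}\geqslant m_1$. Since $x(\epsilon_{n+1})\in I_n$, the real interval $h_{a'+1,a}(I)$ contains a point of $v+\Z$. So $h_{a',a}(I)$ contains a real interval with an integer endpoint, and it meets $(I_n\cup I_{n+1})+\Z$. We have $q_{n+1}+N_n-1\geqslant N_{n+1}>N_n$. By \eqref{equ:nest}, either $(a',n)$ or $(a',n+1)$ is a visit. This contradicts the choice of $a$.

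Hence $h_{i+1,a}(I)$ is a real interval which jumps off under $g_{e_{i+1}}$, for some $i\in[m_1,a)$. By (H1) and Lemma \ref{lem:cone}(a),
\[
h_{i,a}(H_{\beta_2}(I))\subset\Sigma_{\beta'}+k'.
\]
By \eqref{equ:nest}, we have $k'\in g_{e_{i+1}}(Q')\subset Q$ and $k\in\overline I\subset Q$. So $h_{m,i}(k')$ and $h_{m,a}(k)$ are not real, by \eqref{equ:off}. By Lemma \ref{lem:piece}, the continuum $X_m$ is covered by the closures of
\[
h_{m,a}(\Sigma_{\beta_2}+k)\quad\text{and}\quad h_{m,i}(\Sigma_{\beta'}+k').
\]
Proposition \ref{prop:cone2} bounds the hyperbolic diameters of these two sets independently of $m$. This proves the claim of Step 2.

\medskip
\textit{Step 4. The conclusion}. Take distinct points $\xi,\xi'\in X_0$, and let $\xi_a,\xi_a'\in X_a$ be their preimages under $h_{0,a}$. Since $\xi_a\approx\xi_a'$, Koebe's theorem gives $|h_{0,a}'(\xi_a)|\im\xi_a\gtrsim|\xi-\xi'|$. So $h_{0,a}(\D(\xi_a,\im\xi_a))$ contains a disk $D$ about $\xi$ which is independent of $a$. The forward orbit of $\psi(D)$ under $f$ is then bounded and misses $\Delta$. But the critical orbit lies in $\partial\Delta$. By Sullivan's theorem and the classification of Fatou components, every bounded Fatou component is eventually mapped to $\Delta$. This contradiction proves Proposition \ref{prop:weak}, and with it Theorem \ref{thm:weak}.
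\end{proof}

\section{Locally connected Julia sets}

In this section we prove Theorem \ref{thm:main}, first for fixed Siegel disks and then for all periods. The necessity of the condition was recalled in the introduction, so only the sufficiency has to be proved.

\subsection{Fixed Siegel disks}

\begin{prop}\label{prop:fixed}
Let $f$ be as in \S\ref{sec:model}. Then $J(f)$ is locally connected.
\end{prop}

\begin{proof}
Choose $y_0$ so that the curve $\Gamma=\psi(\R+\ii y_0)$ lies in the basin of infinity, and take $M\geqslant y_0+2C_0+2$. Put $\Gamma_n(s)=g^{\circ n}(2^ns+\ii y_0)$. By \eqref{equ:half}, $|\Gamma_k(u)-u|\leqslant y_0+2C_0$ for all $k\geqslant0$ and $u\in\R$. So for fixed $n$ and $s$, the points $\Gamma_k(2^ns)$ with $k\geqslant0$ lie in one integer translate of $Q$. Since
\[
\Gamma_{n+k}(s)=g^{\circ n}\big(\Gamma_k(2^ns)\big),
\]
Proposition \ref{prop:weak} shows that $\Gamma_n$ converges uniformly. The curves $\psi(\Gamma_n([0,1]))=f^{-n}(\Gamma)$ converge to $J(f)$ in the Hausdorff metric. Thus $J(f)$ is a continuous image of $[0,1]$, and it is locally connected.
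\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The passage to higher periods is of a standard kind (compare \cite{Pet98} and \cite{Sch99}). We deduce it from Theorem \ref{thm:weak}.

Let $P(z)=z^2+c$ have an irrationally indifferent cycle of period $p\geqslant2$. By the Douady--Hubbard tuning theorem (\cite{DH85}, \cite{Hai00}), $P$ has a quadratic-like renormalization $F=P^{\circ p}:U\to V$ around $0$. It is hybrid equivalent to a quadratic polynomial $f$ with a fixed point of the same multiplier. Let $L_0$ be the filled Julia set of $F$ and $L_i=P^{\circ i}(L_0)$, with indices modulo $p$. Two distinct sets $L_i$ can only meet at a repelling periodic point \cite[Theorem 7.3]{McM94}.

We also use the classical shrinking lemma \cite[p.\,86]{LM97}: if a closed Jordan disk in $\C$ misses the postcritical set and the Siegel disks, then its pullbacks under $P^{\circ n}$ shrink uniformly as $n\to\infty$.

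\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the Siegel disks $\Delta_i\subset L_i$ are Jordan domains with $0$ on the boundary of one of them. Their boundaries contain no periodic point, so $\overline\Delta_j\cap L_i=\emptyset$ for $i\neq j$. In particular $0\in\partial\Delta_0$, and $f$ satisfies the assumption of \S\ref{sec:model}. By Proposition \ref{prop:fixed}, each $L_i$ is locally connected. The set $Z=\bigcup_i\overline\Delta_i$ contains the postcritical set.

\medskip
\textit{Step 1. Weak expansion for $P$}. For $0<i<p$ we have $(-L_i)\cap Z=\emptyset$. Indeed, if $z\in(-L_i)\cap\overline\Delta_j$, then applying $P$ gives $j=i$, so $\pm z\in L_i$. This is impossible, because $P$ is injective on $L_i$ and $0\notin L_i$.

Let $W_0=W_p=F^{-l}(V)$ with $l$ large. For $0<i<p$, let $W_i$ be the component of $P^{-(p-i)}(W_0)$ containing $L_i$. Then $P^{-1}(W_1)\subset W_0$, and
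\[
P^{-1}(W_{i+1})=W_i\cup(-W_i),\qquad(-\overline W_i)\cap Z=\emptyset\qquad(0<i<p).
\]
We claim that the pullbacks of any sufficiently small connected set $Y_0\subset\C\setminus Z$ shrink uniformly. If $Y_0$ lies in no $W_i$, this follows from the shrinking lemma. Otherwise, a pullback sequence $\{Y_n\}$ runs cyclically through the sets $W_i$ until a first time $m\leqslant\infty$ at which it passes to some $-W_i$ with $0<i<p$. For $n<m$, Theorem \ref{thm:weak} and the hybrid conjugacy give $\diam Y_n\leqslant\varepsilon_n$, where $\varepsilon_n\to0$ does not depend on the sequence. If $n-m$ is large, then $Y_n$ is small by the shrinking lemma. If $n$ is large and $n-m\geqslant0$ is bounded, then $Y_n$ is a pullback of the small set $Y_{m-1}$ under a bounded iterate. This proves the claim.

\medskip
\textit{Step 2. The basin of infinity}. Choose a periodic external ray landing at a repelling periodic point of $L_0$ \cite[\S18]{Mil06}, and an equipotential $\Gamma$. Let $X$ be the union of $\Gamma$, the sets $L_i$, and the parts inside $\Gamma$ of the rays in the orbit of the chosen ray. Then $X$ is a locally connected continuum containing $Z$.

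The rays cut the part of the basin of infinity inside $\Gamma$ into finitely many sectors. Each sector lies in a bounded component of $\C\setminus X$. This component is simply connected and misses $Z$, so all inverse branches of $P^{\circ n}$ are defined on it. By Carath\'eodory's theorem it is a finite union of arbitrarily small connected sets. By Step 1, the $n$-th pullbacks of the sectors shrink uniformly.

In the B\"ottcher coordinate, these pullbacks are finitely many polar rectangles which tile an outer collar of the unit circle. Hence the inverse B\"ottcher map is uniformly continuous near the circle. It extends continuously to the circle, and $J(P)$ is locally connected.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:high}]
If the cycle is a Cremer cycle, then $\theta$ is not a Herman number and the Julia set is not locally connected. Otherwise, by \cite{Che22} or \cite{SY24} and the hybrid conjugacy above, the Siegel disks are Jordan domains, and one of them has the critical point on its boundary exactly when $\theta$ is a Herman number. Now apply Theorem \ref{thm:main}.
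\end{proof}

\begin{rmk}
We do not determine here which rotation numbers outside the high type class satisfy the condition of Theorem \ref{thm:main}. They are expected to be the Herman numbers (see \cite[Conjecture III]{DLZ26}). By Theorem \ref{thm:main}, the quadratic case of that conjecture, which concerns only the Siegel disk, would extend Corollary \ref{cor:high} to every irrational $\theta$.
\end{rmk}

\end{document}
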